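\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\EP}{EP}
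\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Computing branching multiplicities]{Computing branching multiplicities\\ from the characters of Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real reductive algebraic group and $K$ a maximal compact subgroup. Wan conjectured a formula for the multiplicities of $K$-types in terms of the leading germs of the character, and proved it for $GL(n,\R)$ and for complex groups. We prove it for every $G$, with the integrals taken as principal values. More generally, for every reductive spherical subgroup $H$ we obtain such a formula for the Euler characteristic of relative Lie algebra homology. The formula contains one constant for each regular nilpotent orbit of certain centralizers, and we determine these constants.
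\end{abstract}

\maketitle

\section{Introduction}

Let $G=\mathbf G(\R)$, with $\mathbf G$ connected and reductive. Let $\mathbf H\subset\mathbf G$ be a reductive subgroup defined over $\R$, and let $H$ be an open subgroup of $\mathbf H(\R)$. Our standing assumption is that $H$ is spherical, i.e., $\mathbf H(\C)$ has an open orbit on the complex flag variety. Choose a Cartan involution $\theta$ preserving $H$, and put $K=G^\theta$ and $L=H\cap K$. We write the real Lie algebras as
\[
\fg=\fk\oplus\fp,\qquad \fh=\fl\oplus\fr,\qquad \fp=\fr\oplus\fq .
\]
These sums are orthogonal for an invariant form $B$, negative on $\fk$ and positive on $\fp$, by which we identify $\fg$ with $\fg^*$. A subscript $t$ denotes the subspace fixed by $\Ad t$, and we omit $\Ad$ and $\ad$ inside determinants. For semisimple $t$ we set $D^G(t)=|\det(1-t\,|\,\fg/\fg_t)|$, and likewise for $H$.

Let $M$ be a $(\fg,K)$-module of finite length, and let $F$ be a finite-dimensional representation of $H$ with character $\chi_F$. The branching invariant we study is
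\[
\EP(M,F)=\sum_i(-1)^i\dim H_i(\fh,L;M\otimes F^*).
\]
The homology is finite-dimensional; see \cite{Li}, or Lemma \ref{ep} below. If $H=K$ and $F$ is irreducible, then $\EP(M,F)$ is the multiplicity $[M:F]$ of the $K$-type $F$.

On the analytic side, $M$ has a distribution character $\Theta_M$. Near a semisimple element $t$, the most singular part of $\Theta_M$ is described by numbers $c_\cO(t)$, one for each regular nilpotent orbit $\cO$ of $\fg_t$ \cite{BV}, \cite{BP}.

Waldspurger \cite{Wa} found that $p$-adic Gross--Prasad multiplicities are integrals of such numbers. For real unitary groups the corresponding result is due to Beuzart-Plessis \cite{BP}; see \cite{CLR} for a recent application. Prasad \cite{Pr} proposed that for arbitrary representations these integrals should compute Euler characteristics. Wan \cite{W} then formulated a conjectural integral formula for general spherical pairs. In particular he conjectured a formula for $K$-types, which he proved for $GL(n,\R)$ and for complex groups. Another known case is the diagonal subgroup of $H\times H$, where $\EP$ is the elliptic pairing of characters \cite{HMS}.

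Our goal is a formula for all real pairs $(G,H)$ as above. It is Theorem \ref{main}:
\begin{equation}\label{intro main}
\EP(M,F)=\sum_Y\frac1{|\pi_0(N_L(Y))|}\,
\pv\!\int_Y D^H(t)\Big(\sum_{\cO}\kappa_\cO\,c_\cO(t)\Big)\chi_F(t^{-1})\,dt .
\end{equation}
Here $Y$ runs over finitely many cosets of tori in $L$, and the constants $\kappa_\cO$ do not depend on $M$ or $F$. We give each $\kappa_\cO$ as an explicit integral, and we evaluate their sum. For symmetric pairs we show that the constants attached to one $Y$ are all equal. This proves Wan's conjecture on $K$-types. For $H=K$ the result can be written as a sum over the conjugacy classes of $\theta$-stable Cartan subgroups $J=TA$ (Theorem \ref{ktypes}):
\begin{equation}\label{intro K}
[M:F]=\sum_{J}\frac1{|W(G,J)|}\,\pv\!\int_T
\frac{\prod_{\alpha\in\Delta_c^+}|1-\alpha(t)|}{\prod_{\beta\in\Delta_n^+}|1-\beta(t)|}\;
\Theta_M^J(t)\,\chi_F(t^{-1})\,dt .
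\end{equation}
In this formula $\Delta_c^+$ and $\Delta_n^+$ are the positive compact and noncompact imaginary roots of $J$, and
\[
\Theta^J_M(t)=\lim_{a\in A,\ a\to1}D^G(ta)^{1/2}\Theta_M(ta),
\]
the limit being taken through regular elements $ta$.

The integrals can diverge, already for $SL(2,\R)$, so a regularization has to be specified. The symbol $\pv$ means that the contour is moved slightly into the complexified torus and the result is averaged over all directions. It gives the ordinary integral whenever that converges absolutely. For noncompact $H$ our result concerns the algebraic Euler characteristic only. We do not prove vanishing of higher homology, or a comparison with continuous invariant functionals.

The method comes from Mehdi, Pand\v zi\'c, Vogan and Zierau \cite{MPVZ1}, \cite{MPVZ2}. They show that another Euler characteristic, the dimension of the Dirac index, is a linear function of the associated cycle when the associated variety has a critical dimension. The coefficients are attached to the orbits alone, and in \cite{MPVZ2} they are found by specializing a Koszul identity so that nearly all its terms disappear. We apply this idea at every $t\in L$. Sphericity says that the $t$-fixed part of the associated variety never exceeds the critical dimension, and the cosets $Y$ are where it can reach it. The specialization we use is to the ring of functions on the nilpotent cone. Two further ingredients are needed: a decomposition of boundary values (Proposition \ref{limit}), and a version at $t$, for regular orbits, of the theorem of Schmid and Vilonen \cite{SV} (Theorem \ref{compare}).

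Section 2 recalls the two kinds of multiplicities, and Section 3 contains the facts about boundary values. The multiplicities are compared in Section 4. Sections 5--7 treat in turn spherical, symmetric and maximal compact subgroups.

\section{Regular nilpotent orbits and their multiplicities}

Put $n(\fg)=\frac12(\dim\fg-\rank\fg)$, and let $\cN$ be the nilpotent cone in $\fp_\C$. The identity component $K^0_\C$ has finitely many orbits on $\cN$, all of dimension at most $n(\fg)$. Those of dimension $n(\fg)$ are called regular, and we write $\cR(\fg)$ for the set of them. It is nonempty exactly when $\fg$ is quasi-split. In that case let $\fa\subset\fp$ be maximal abelian, of dimension $r$. We use the following results of \cite{KR}.
\begin{itemize}
\item We have $\dim\fp=r+n(\fg)$. The ring $\C[\fp]^{K^0}\cong\C[\fa]^{W(\fg,\fa)}$ has free generators of degrees $d_1,\dots,d_r$. They form a regular sequence generating the ideal of $\cN$. The components of $\cN$ are the closures of the regular orbits.
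\item The group $A_2=\{a\in\exp(i\ad\fa)\mid a^2=1\}$ acts transitively on $\cR(\fg)$.
\end{itemize}

The Kostant--Sekiguchi correspondence attaches a real nilpotent orbit to each $\cO\in\cR(\fg)$. Let $\hat\mu_\cO$ be the Fourier transform of its canonical measure, with the conventions of \cite{SV}. This is a locally integrable invariant function on $\fg$, homogeneous of degree $-n(\fg)$, and it is killed by the Laplacian of $B$. For regular semisimple $X$ let $D^\fg(X)=|\det(X\,|\,\fg/\fg_X)|$, where $\fg_X$ is the centralizer. The next facts can be found in \cite{BP}, Sections 3.4, 4.2 and 4.4; see also \cite{BV}.

The function $(D^\fg)^{1/2}\hat\mu_\cO$ is locally constant on the regular semisimple set. For quasi-split $\fg$,
\begin{equation}\label{sum mu}
(D^\fg)^{1/2}\sum_{\cO\in\cR(\fg)}\hat\mu_\cO=
\begin{cases}|W(\fg,\fa)|&\text{on the Cartan subalgebra containing }\fa,\\
0&\text{on Cartan subalgebras not conjugate to it.}\end{cases}
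\end{equation}
For $t\in K$ there are unique numbers $c_\cO(t)$, $\cO\in\cR(\fg_t)$, such that
\begin{equation}\label{germ}
D^{\fg_t}(X)^{1/2}\Big(\Theta_M(t\exp X)-\sum_\cO c_\cO(t)\hat\mu_\cO(X)\Big)=O(|X|)
\end{equation}
for small regular semisimple $X\in\fg_t$. As $(D^{\fg_t})^{-1/2}$ is locally integrable, it follows that $\eps^{n(\fg_t)}\Theta_M(t\exp\eps X)$ tends to $\sum c_\cO(t)\hat\mu_\cO$ in $L^1_{\rm loc}(\fg_t)$ as $\eps\downarrow0$. Each $\hat\mu_\cO$ has an expansion of the same kind at every $X_0\in\fk$, with $X_0+X$ in place of $t\exp X$.

We turn to the algebraic multiplicities. By a \emph{nilpotent module} we mean a finitely generated graded $S(\fp_\C)$-module $\cM$ supported on $\cN$, with a compatible action of an open subgroup $K'$ of $K$. The main example is $\gr M$, for a $K$-stable good filtration \cite{Vo}. For $k\in K'$ and $s>0$ put
\[
\chi_\cM(k,s)=\sum_je^{-js}\tr(k\,|\,\cM_j).
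\]
The product $\chi_\cM(\exp X,s)\det(s-X\,|\,\fp)$ is analytic near $(0,0)\in\fk\times\R$. By \cite{CG}, Section 6.6, it vanishes there to order at least $\dim\fp-n(\fg)$, and its Taylor term of this degree is $\sum_{\cO\in\cR(\fg)} m_\cO(\cM)P_\cO(X,s)$. Here $m_\cO(\cM)$ is the multiplicity of $\cM$ along $\overline\cO$, and the polynomial $P_\cO$ is the multidegree of $\overline\cO$. We set
\[
e_\cO(X,s)=P_\cO(X,s)/\det(s-X\,|\,\fp).
\]
This function is homogeneous of degree $-n(\fg)$, and it is easy to write down. Let $\fu$ be the nilradical of the Borel subalgebra containing a point of $\cO$; it is $\theta$-stable. The homogeneous bundle with fibre $\fu\cap\fp_\C$ over the flag variety of $K^0_\C$ resolves $\overline\cO$. So for $X$ in the corresponding Cartan subalgebra of $\fk$, the fixed point formula gives
\[
e_\cO(X,s)=\sum_{w\in W(K^0)}\ \prod_{\alpha\in\Delta(\fu\cap\fk_\C)}\frac{-1}{w\alpha(X)}
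\prod_{\beta\in\Delta(\fu\cap\fp_\C)}\frac1{s+w\beta(X)} .
\]

\begin{lemma}\label{local}
Let $\cM$ be a nilpotent module and let $t\in K'$. The function $\chi_\cM(t\exp X,s)\det(s-X\,|\,\fp_t)$ is analytic near $(0,0)\in\fk_t\times\R$ and vanishes to order at least $\dim\fp_t-n(\fg_t)$. Its Taylor term of this degree is
\[
\sum_{\cO\in\cR(\fg_t)}m_\cO(t)P_\cO(X,s)
\]
for certain numbers $m_\cO(t)$, additive in $\cM$, with $m_\cO(1)=m_\cO(\cM)$.
\end{lemma}

\begin{proof}
Let $\fp'$ be the orthogonal complement of $\fp_t$ in $\fp$. Each $\Tor_i^{S(\fp'_\C)}(\cM,\C)$ is a nilpotent module for $\fg_t$. The action of $t$ on it commutes with $S(\fp_{t,\C})$, so it is a finite sum of eigenspaces $\cM_{i,\zeta}$, which are again nilpotent modules. The Koszul complex gives
\[
\chi_\cM(t\exp X,s)\det(1-e^{-s}t\exp X\,|\,\fp')=\sum_{i,\zeta}(-1)^i\zeta\,\chi_{\cM_{i,\zeta}}(\exp X,s).
\]
The determinant is nonzero at $(0,0)$. Hence the lemma holds with
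\[
m_\cO(t)=\det(1-t\,|\,\fp')^{-1}\sum_{i,\zeta}(-1)^i\zeta\,m_\cO(\cM_{i,\zeta}).\qedhere
\]
\end{proof}

\section{Some general facts about boundary values}

Let $V$ be a Euclidean space and let $\Psi$ be a finite list of real linear forms on $V$; repetitions and zeros are allowed. We consider functions
\[
\Phi(x,s)=\frac{P(x,s)}{Q_\Psi(x,s)},\qquad Q_\Psi(x,s)=\prod_{\alpha\in\Psi}(s-i\alpha(x)),
\]
where $P$ is analytic near $U\times\{0\}$ for an open set $U\subset V$. We want to let $s$ decrease to $0$.

\begin{lemma}\label{laurent}
As $s\downarrow0$ there is an asymptotic expansion $\Phi(\cdot,s)\sim\sum_{k\ge-\#\Psi}s^k\Phi^{(k)}$ in distributions on $U$. Each $\Phi^{(k)}$ depends continuously on $P$ in the $C^\infty$ topology. If $P$ is a polynomial, the expansion holds in tempered distributions.
\end{lemma}

\begin{proof}
If $\sum c_\alpha\alpha=0$ and $\sum c_\alpha=1$, then $s=\sum c_\alpha(s-i\alpha)$. Using this repeatedly, we write $1/Q_\Psi$ as a linear combination of terms $s^{-j}/Q_I$, where the sublist $I$ is empty or lies in an open half-space. For such $I$ and a Schwartz function $\varphi$,
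\[
\int_V\frac{\varphi(x)}{Q_I(x,s)}\,dx=\int_{\R_+^I}e^{-s\sum\tau_\alpha}\,\hat\varphi\Big(\sum\tau_\alpha\alpha\Big)\,d\tau .
\]
Since $|\sum\tau_\alpha\alpha|$ is bounded below by a positive multiple of $\sum\tau_\alpha$, the right side is smooth for $s\ge0$. Its derivatives are bounded by Schwartz seminorms of $\varphi$. It remains to expand $P$ in powers of $s$.
\end{proof}

Next we define principal values. Let $E$ be a Euclidean space and let $f=p/\prod\beta_j$, with $p$ analytic and the $\beta_j$ nonzero real linear forms. If no $\beta_j$ vanishes at $v\in E$, the distribution
\[
\lim_{\eta\downarrow0}\ p(x)\prod\beta_j(x+i\eta v)^{-1}
\]
exists and depends only on the signs of the $\beta_j(v)$. We let $\pv_Ef$ be its average over the unit sphere, or equivalently over a standard Gaussian vector $v$. For $E=0$ it is the value of $f$. The construction is local, is independent of the way $f$ is written as a fraction, and is continuous in $p$. If $f$ is locally integrable then it has no poles, and $\pv_Ef=f$.

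By the \emph{order} of a fraction at a point, or along a subspace, we mean the order of vanishing of the numerator minus that of the denominator. A \emph{flat} of a list of linear forms is an intersection of some of their kernels; the whole space is included.

\begin{lemma}\label{gauss}
Let $m=\dim E>0$. Suppose that $f=p/\prod\beta_j$ is homogeneous of degree $-m$ and has order at least $-\codim E'$ along every flat $E'$ of the $\beta_j$. Then $\langle\pv_Ef,e^{-|x|^2/2}\rangle=0$.
\end{lemma}

\begin{proof}
We first show that $f$ is a linear combination of fractions $1/(\beta_{j_1}\cdots\beta_{j_m})$ whose factors form a basis of $E^*$. This is trivial for $m=0$. We use induction on $m$ and on the number of hyperplanes; if there are none, then $f=0$. Let $\beta$ be one of the forms. The pole along $\ker\beta$ is at most simple, and $(\beta f)|_{\ker\beta}$ satisfies the hypotheses in dimension $m-1$. Write it as a combination of basic fractions, lift these to $E$, and divide by $\beta$. Subtracting the result from $f$ removes the pole along $\ker\beta$ and preserves the hypotheses.

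So let $f=1/(\beta_1\cdots\beta_m)$, and let $\Sigma$ be the Gram matrix of the basis $\beta_j$. For $\sigma=\pm1$,
\[
(\beta+i0\sigma)^{-1}=-\frac i2\int_\R(\sigma+\sgn\tau)e^{i\tau\beta}\,d\tau .
\]
The pairing in question is therefore a multiple of
\[
I_m(\Sigma)=\mathbb E\prod_{j=1}^m(\sgn\xi_j+\sgn\tau_j),
\]
where $\xi$ and $\tau$ are independent centered Gaussian vectors with covariances $\Sigma$ and $\Sigma^{-1}$. Clearly $I_1=0$. For $m=2$ the two correlation coefficients are opposite, so $I_2=\mathbb E\sgn(\xi_1\xi_2)+\mathbb E\sgn(\tau_1\tau_2)=0$.

Let $m\ge3$, and regard the expectation as a function of the two covariance matrices separately. For $j\ne k$, the derivative of the Gaussian density in $\Sigma_{jk}$ is its mixed derivative in $\xi_j,\xi_k$ \cite{Pl}. After integration by parts, the derivative of the expectation is a multiple of
\[
\mathbb E\Big(\prod_{l\ne j,k}(\sgn\xi_l+\sgn\tau_l)\ \Big|\ \xi_j=\xi_k=0\Big).
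\]
At $(\Sigma,\Sigma^{-1})$, the conditional covariance of the remaining $\xi_l$ is inverse to the covariance of the remaining $\tau_l$. So this is a value of $I_{m-2}$, which is zero by induction. The expectation is unchanged if a coordinate of $\xi$ is multiplied by a positive number, so the derivatives in the diagonal entries vanish too. The same argument applies to $\tau$. Thus $I_m$ is constant, and it vanishes when $\Sigma$ is the identity.
\end{proof}

For a flat $E$ of $\Psi$, let $\Psi_E$ be the sublist of forms vanishing on $E$. Let $E_x$ be the smallest flat containing $x$. We call $\Phi$ \emph{tame} if its order at $(x,0)$ is at least $-\codim E_x$ for every $x\in U$. It then has a leading term
\[
\Phi_x(z,s)=\lim_{\eps\to0}\eps^{\codim E_x}\Phi(x+\eps z,\eps s),\qquad z\in E_x^\perp .
\]
The numerators converge in $C^\infty$, so $\Phi_x$ is tame for the list $\Psi_{E_x}$. It is homogeneous of degree $-\dim E_x^\perp$.

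The following decomposition resembles the residue calculus of \cite{HO}. The scaling argument in its proof is the one familiar from \cite{EG}.

\begin{proposition}\label{limit}
Let $\Phi$ be tame. If $E_x=E$, then
\[
f_E(x)=\lim_{s\downarrow0}\int_{E^\perp}\Phi_x(z,s)e^{-|z|^2/2}\,dz
\]
exists. The function $f_E$ on $E\cap U$ is an analytic function divided by a product of linear forms, and
\[
\lim_{s\downarrow0}\Phi(\cdot,s)=\sum_E\pv_Ef_E .
\]
The sum is over all flats, and each term is viewed as a distribution on $U$ supported on $E$.
\end{proposition}

\begin{proof}
Let $E_0$ be the smallest flat. We use induction on $c=\codim E_0$. If $c=0$, tameness says that $\Phi$ is analytic, and the assertion is clear.

Let $c>0$ and $E\ne E_0$. By induction and Lemma \ref{laurent}, the limit defining $f_E$ exists on the finite-dimensional space of tame functions on $E^\perp$ that are homogeneous of degree $-\dim E^\perp$. Now $P$ vanishes along $E\times\{0\}$ to order at least $k_E=\#\Psi_E-\codim E$. It follows that
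\begin{equation}\label{fE}
f_E(x)=\frac{(\partial_EP)(x,0)}{Q_{\Psi\setminus\Psi_E}(x,0)},
\end{equation}
where $\partial_E$ is a constant coefficient operator, homogeneous of order $k_E$ and independent of $P$. So $\pv_Ef_E$ is defined and is continuous in $P$. We also see from \eqref{fE} that the order of $f_E$ along a flat $E'\subset E$ is at least
\begin{equation}\label{ord fE}
k_{E'}-k_E-(\#\Psi_{E'}-\#\Psi_E)=-(\dim E-\dim E').
\end{equation}

Put $R^{(k)}(\Phi)=\Phi^{(k)}$ for $k<0$, and
\[
R^{(0)}(\Phi)=\Phi^{(0)}-\sum_{E\ne E_0}\pv_Ef_E .
\]
Near a point $x\notin E_0$ we can replace $\Psi$ by $\Psi_{E_x}$ and apply the inductive assumption. Hence all the $R^{(k)}(\Phi)$ are supported on $E_0$. In coordinates $y\in E_0$ and $z\in E_0^\perp$, they are locally finite sums
\[
R^{(k)}(\Phi)=\sum_\gamma u_{k,\gamma}(y)\,\partial^\gamma\delta(z).
\]
Consider the tame functions $\Phi^\eps(y+z,s)=\eps^c\Phi(y+\eps z,\eps s)$. The function $f_E$ attached to $\Phi^\eps$ is $\eps^{c-\codim E}f_E(y+\eps z)$, and $\pv_E$ commutes with this dilation. Therefore
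\[
R^{(k)}(\Phi^\eps)(y+z)=\eps^{c+k}R^{(k)}(\Phi)(y+\eps z)=\sum_\gamma\eps^{k-|\gamma|}u_{k,\gamma}(y)\,\partial^\gamma\delta(z).
\]
As $\eps\to0$, the numerator of $\Phi^\eps$ converges in $C^\infty$ to that of $\Phi^0(y+z,s)=\Phi_y(z,s)$. So the left side converges, and this forces $u_{k,\gamma}=0$ unless $k=0$ and $\gamma=0$. We conclude that $\lim_{s\downarrow0}\Phi(\cdot,s)$ exists, and that
\[
R^{(0)}(\Phi)=u_{0,0}(y)\delta(z)=R^{(0)}(\Phi^0).
\]

The function $\Phi^0$ is a finite sum of analytic functions of $y$ times homogeneous tame functions of $(z,s)$. To identify $u_{0,0}$ we may thus assume that $E_0=0$ and that $\Phi$ is homogeneous of degree $-\dim V$. Then
\[
\lim_{s\downarrow0}\Phi(\cdot,s)=u_{0,0}\,\delta+\sum_{E\ne0}\pv_Ef_E
\]
in tempered distributions, and each $f_E$ is homogeneous of degree $-\dim E$. Pair both sides with $e^{-|z|^2/2}$. By \eqref{ord fE} and Lemma \ref{gauss} the sum contributes nothing, so $u_{0,0}=f_{E_0}$.
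\end{proof}

\section{Associated cycles at elliptic elements}

Fix a $K$-stable good filtration of $M$, and let $m_\cO(t)$ be the numbers attached to $\gr M$ by Lemma \ref{local}. We compare them with the $c_\cO(t)$ by means of the $K$-character $\Theta_M^K=\sum_F[M:F]\chi_F$, which is a distribution on $K$.

\begin{lemma}\label{restrict}For $t\in K$, as distributions in $X\in\fk_t$,
\[
\lim_{\eps\downarrow0}\eps^{n(\fg_t)}\Theta^K_M(t\exp\eps X)=\sum_{\cO\in\cR(\fg_t)}c_\cO(t)\,\hat\mu_\cO|_{\fk_t}.
\]
If $u$ is a linear combination of the $\hat\mu_\cO$, $\cO\in\cR(\fg)$, the same statement holds for $u|_\fk$ at any $X_0\in\fk$.
\end{lemma}

\begin{proof}
We may assume that $M$ is irreducible. Since $\Theta_M$ is invariant and is an eigendistribution of the Casimir operator, its wave front set at $g$ consists of $B$-isotropic vectors fixed by $\Ad g$. No nonzero vector in $\fp$ is isotropic. Moreover $\fg_g\subset\fg_t$ when $g=t\exp X$ with $X\in\fg_t$ small. So the pullbacks of $\Theta_M$ to $K$, and to neighborhoods of $0$ in $\fg_t$ and $\fk_t$, are defined and compatible with each other (\cite{Ho}, Section 8.2).

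The pullback to $K$ is $\Theta^K_M$; compare \cite{DHV}. Indeed, let $\pi$ be a Hilbert globalization of $M$ and let $\varphi\in C^\infty(K)$. Then $\pi(\varphi)$ is of trace class, and $\int_K\Theta_M(gk)\varphi(k)\,dk$ is the continuous function $\tr(\pi(g)\pi(\varphi))$. Its value at $g=1$ is $\Theta^K_M(\varphi)$.

It remains to interchange restriction and the scaling limit. By Harish-Chandra's descent \cite{HC}, there is a positive analytic function $j$ near $0\in\fg_t$, with $j(0)=1$, such that $j(X)\Theta_M(t\exp X)$ is an eigendistribution of $\Delta_{\fp_t}-\Delta_{\fk_t}$. Here $\Delta$ is the Euclidean Laplacian. If $\lambda$ is the eigenvalue, then
\[
v_\eps(X)=\eps^{n(\fg_t)}j(\eps X)\Theta_M(t\exp\eps X)
\]
satisfies $\Delta_{\fp_t}v_\eps=(\Delta_{\fk_t}+\eps^2\lambda)v_\eps$. It converges in $L^1_{\rm loc}$ to $v_0=\sum c_\cO(t)\hat\mu_\cO$. For $\varphi\in C_c^\infty(\fk_t)$ and $X'\in\fp_t$, put $v_\eps[\varphi](X')=\int v_\eps(X+X')\varphi(X)\,dX$. For every $l\ge0$,
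\[
\Delta_{\fp_t}^l\,v_\eps[\varphi]=v_\eps[(\Delta_{\fk_t}+\eps^2\lambda)^l\varphi]
\]
converges in $L^1_{\rm loc}(\fp_t)$. By elliptic regularity $v_\eps[\varphi]\to v_0[\varphi]$ in $C^\infty$, and we evaluate at $X'=0$.

The proof for $u$ is the same, using descent on the Lie algebra.
\end{proof}

\begin{lemma}\label{indep}
The distributions $\hat\mu_\cO|_\fk$, $\cO\in\cR(\fg)$, are linearly independent.
\end{lemma}

\begin{proof}
We use induction on $\dim\fg$. The center plays no role and the abelian case is trivial, so let $\fg$ be semisimple and quasi-split. Suppose that $u=\sum a_\cO\hat\mu_\cO$ has $u|_\fk=0$.

Let $X_0\in\fk$ be nonzero. By Lemma \ref{restrict} and the inductive assumption for $\fg_{X_0}$, all coefficients in the expansion \eqref{germ} of $u$ at $X_0$ vanish. Hence $(D^\fg)^{1/2}u$ tends to $0$ as we approach $X_0$ through regular semisimple elements of $\fg_{X_0}$.

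Now let $\ft\oplus\fa'$ be a $\theta$-stable Cartan subalgebra with compact part $\ft\ne0$. For generic $X_0\in\ft$ and $X'\in\fa'$, the element $X_0+\eps X'$ is regular for all $\eps>0$. The locally constant function $(D^\fg)^{1/2}u$ is constant on this ray, so it vanishes there. Thus $u$ vanishes on all Cartan subalgebras that are not split.

If there is a split Cartan subalgebra, its chambers are all conjugate. So in any case \eqref{sum mu} shows that $u=a\sum\hat\mu_\cO$ for a constant $a$. The projection of the real nilpotent cone to $\fk$ is proper, so $\sum\hat\mu_\cO|_\fk$ is the Fourier transform of a nonzero positive measure. Hence $a=0$ and $u=0$. By Fourier inversion all $a_\cO$ are zero.
\end{proof}

We now compute the limit in Lemma \ref{restrict} algebraically. The multiplicity $[M:F]$ is bounded by a constant times $\dim F$, so $\chi_{\gr M}(\cdot,s)\to\Theta^K_M$ in distributions on $K$. By invariance, the same holds on the slice $X\mapsto t\exp X$, for $X$ near $0$ in $\fk_t$.

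An invariant distribution on $\fk_t$ is determined by its values on invariant test functions. Weyl's integration formula therefore lets us apply Lemma \ref{laurent} on a Cartan subalgebra of $\fk_t$. Write $\nu_\cO$ for the coefficient of $s^0$ in the resulting expansion of $e_\cO(\cdot,s)$. The coefficient of $s^0$ for
\[
\eps^{n(\fg_t)}\chi_{\gr M}(t\exp\eps X,\eps s)
\]
is $\eps^{n(\fg_t)}\Theta_M^K(t\exp\eps X)$. By Lemma \ref{local}, the numerator of the displayed function converges to that of $\sum m_\cO(t)e_\cO$. Comparing with Lemma \ref{restrict}, we get
\begin{equation}\label{two limits}
\sum_\cO m_\cO(t)\,\nu_\cO=\sum_\cO c_\cO(t)\,\hat\mu_\cO|_{\fk_t}.
\end{equation}

Next we check that $\nu_\cO=\hat\mu_\cO|_{\fk_t}$, a form of a result of Vergne \cite{Ve}. Both sides depend only on $[\fg_t,\fg_t]$. Consider the real points of the simply connected algebraic group with this Lie algebra; they form a connected group. It has a module $A_{\mathfrak b}$, for a suitable $\theta$-stable Borel subalgebra $\mathfrak b$, whose associated variety is $\overline\cO$ (see \cite{Tr}, Section 5). The main theorem of \cite{SV} says that the associated cycle equals the wave front cycle, so $m_{\cO'}(1)=c_{\cO'}(1)$ for all $\cO'$. For this module, \eqref{two limits} at the identity is the required equality.

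Returning to $M$ and using Lemma \ref{indep}, we obtain the following.

\begin{theorem}\label{compare}
For every $(\fg,K)$-module $M$ of finite length, every $t\in K$ and every $\cO\in\cR(\fg_t)$, we have $m_\cO(t)=c_\cO(t)$. \qed
\end{theorem}

\section{The case of a spherical subgroup}

From now on, compact groups and their cosets carry invariant measures of total mass one.

\subsection{The Euler characteristic}

\begin{lemma}\label{ep}
The ring $\C[\fq]^L$ is a finite module over $\C[\fg]^G$. The spaces $H_i(\fh,L;M\otimes F^*)$ are finite-dimensional, and
\[
\EP(M,F)=\lim_{s\downarrow0}\int_L\chi_{\gr M}(k,s)\det(1-e^{-s}k\,|\,\fr)\,\chi_F(k^{-1})\,dk .
\]
\end{lemma}

\begin{proof}
Since $H$ is spherical, $\C[\fh^\perp]^{\fh}$ is finite over $\C[\fg]^G$ (\cite{Kn}, Section 7). So the only nilpotent element of $\fh^\perp_\C$ with a closed $\mathbf H(\C)$-orbit is $0$.

Let $x\in\cN\cap\fq_\C$ have a closed $L_\C$-orbit. We may take $x$ of minimal length in that orbit, for the Hermitian form defined by $B$ and $\theta$. Then $[\fl_\C,x]$ is orthogonal to $x$. So is $[\fr_\C,x]$, because it lies in $\fk_\C$. By \cite{KN}, the $\mathbf H(\C)$-orbit of $x$ is closed, and hence $x=0$. Thus the invariants of positive degree in $\C[\fg]^G$ have only one common zero in $\operatorname{Spec}\C[\fq]^L$. This gives the first statement.

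The relative homology is computed by the complex $(\bigwedge^i\fr_\C\otimes M\otimes F^*)^L$. Filter it using the filtration of $M$, with $\fr$ in degree one. The homology of the graded complex is
\[
\big(\Tor_i^{S(\fr_\C)}(\gr M,\C)\otimes F^*\big)^L .
\]
This is a finitely generated $\C[\fq]^L$-module, killed by a power of the augmentation ideal of $\C[\fg]^G$. It is therefore finite-dimensional. The filtration is exhaustive and bounded below, so the original complex has finite-dimensional homology with the same Euler characteristic. The integral in the statement is the Euler characteristic of the graded complex, with degree $j$ counted with weight $e^{-js}$.
\end{proof}

For $t\in L$, let $L_t$ be the identity component of the centralizer of $t$ in $L$. Let $\fz_t$ be the intersection of $\fl$ with the center of $\fg_t$. Then $Z_t=\exp\fz_t$ is a closed central torus in $L_t$.

\begin{lemma}\label{descent}
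The pair $(\fg_t,\fh_t)$ is spherical, and $\dim\fh_t-\dim\fz_t\ge n(\fg_t)$.
\end{lemma}

\begin{proof}
This is also in \cite{W}. The group $\mathbf H(\C)$ has finitely many orbits on the flag variety \cite{Br}. At a point $b$ fixed by $t$, the tangent space to the fixed locus of $t$ in the orbit of $b$ is $\fh_{t,\C}\cdot b$. So the connected centralizer of $t$ in $\mathbf H(\C)$ has finitely many orbits on the fixed locus. Each component of the fixed locus in the flag variety is a flag variety of $\fg_t$. It has dimension $n(\fg_t)$, and $\fz_t$ acts trivially on it.
\end{proof}

We call a coset $Y=tZ_t$ a \emph{layer}. The objects $\fg_t$, $L_t$, $Z_t$, and so on, are the same for all generic points of $Y$, and we write them as $\fg_Y$, $L_Y$, $Z_Y$. The identity component of the normalizer $N_L(Y)$ is $L_Y$. We say that $Y$ is \emph{relevant} if
\[
\fg_Y\text{ is quasi-split}\qquad\text{and}\qquad\dim\fh_Y-\dim Y=n(\fg_Y).
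\]
These are the conditions of quasi-splitness, minimality and ellipticity of \cite{W}, except that we do not divide by the center of $G$.

For relevant $Y$ and $\cO\in\cR(\fg_Y)$, define
\begin{equation}\label{kappa}
\kappa_\cO=\lim_{s\downarrow0}\int_{\fl_Y/\fz_Y}e_\cO(X,s)\det(s-X\,|\,\fr_Y)\,e^{-|X|^2/2}\,dX .
\end{equation}
Here $\fl_Y/\fz_Y$ is identified with the orthogonal complement of $\fz_Y$, and $dX$ corresponds to the measure of mass one on $L_Y/Z_Y$. The existence of the limit is part of the next proposition.

\subsection{The formula}

Call $C=tS$ a \emph{Cartan coset} if $t\in L$ and $S$ is a maximal torus of $L_t$. Then $S$ is also a maximal torus of $L_{t'}$ for all $t'\in C$. There are finitely many conjugacy classes of Cartan cosets. Weyl's integration formula for the possibly disconnected group $L$ is the following sum over these classes, for class functions $f$:
\begin{equation}\label{weyl}
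\int_Lf(k)\,dk=\sum_C\frac1{|N_L(C)/S|}\int_Cf(t)\det(1-t\,|\,\fl/\fs)\,dt .
\end{equation}
Each $C$ contains finitely many layers. They are the components of the sets on which some of the eigenvalues of $C$ on $\fg_\C$ equal $1$.

\begin{proposition}\label{torus}
The limits \eqref{kappa} exist. Let $\cM$ be a nilpotent module with $L\subset K'$, and let
\[
\Phi(t,s)=\chi_\cM(t,s)\det(1-e^{-s}t\,|\,\fr)\det(1-t\,|\,\fl/\fs),\qquad t\in C .
\]
Then for $\varphi\in C^\infty(C)$,
\[
\lim_{s\downarrow0}\int_C\Phi(t,s)\varphi(t)\,dt=\sum_Y|W(L_Y)|\,\pv\!\int_YD^H(t)\sum_\cO\kappa_\cO\,m_\cO(t)\,\varphi(t)\,dt,
\]
where $Y$ runs over the relevant layers in $C$, and $W(L_Y)$ is the Weyl group.
\end{proposition}

\begin{proof}
Fix $t\in C$. Let $\Psi$ be the list of forms $\alpha$ such that the $i\alpha$ are the weights of $\fs$ on $\fg_{t,\C}$. Near $X=0$, the function $\Phi(t\exp X,s)$ has the form $P/Q_\Psi$. The flats of $\Psi$ correspond to the layers in $C$ through $t$, and the smallest flat is $\fz_t$.

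The two determinants in $\Phi$ vanish at $(t,0)$ to orders $\dim\fr_t$ and $\dim\fl_t-\dim\fs$. By Lemmas \ref{local} and \ref{descent}, the order of $\Phi$ at $(t,0)$ is at least
\[
-n(\fg_t)+\dim\fh_t-\dim\fs\ \ge\ -(\dim\fs-\dim\fz_t).
\]
Since $t$ is arbitrary, $\Phi$ is tame. The leading term $\Phi_t$ is zero if the inequality is strict or if $\cR(\fg_t)$ is empty. Otherwise $Y=tZ_t$ is relevant, and
\begin{equation}\label{lead}
\Phi_t(X,s)=D^H(t)\sum_\cO m_\cO(t)\,e_\cO(X,s)\det(s-X\,|\,\fr_t)\det(-X\,|\,\fl_t/\fs).
\end{equation}
We have used that $\det(1-t\,|\,\fh/\fh_t)$ is positive, since $t$ acts orthogonally.

Apply this at the identity to the module $\C[\overline\cO]$, for the spherical pair $(\fg_t,\fh_t)$ with compact group $L_t$. We see that each summand of \eqref{lead} is tame by itself. Proposition \ref{limit} now shows that the integral of
\[
e_\cO(X,s)\det(s-X\,|\,\fr_t)\det(-X\,|\,\fl_t/\fs)\,e^{-|X|^2/2}
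\]
over $\fs/\fz_t$ has a limit. Normalize the measure so that $S/Z_t$ has mass one. By Weyl's integration formula for $\fl_t/\fz_t$, the limit \eqref{kappa} exists, and the present limit is $|W(L_t)|\kappa_\cO$.

The measure on $C$ is locally the product of those on $Y$ and on $S/Z_Y$. The formula follows from Proposition \ref{limit} and a partition of unity.
\end{proof}

Take $\cM=\gr M$, and substitute Proposition \ref{torus} into \eqref{weyl} and Lemma \ref{ep}. We get a sum over conjugacy classes of pairs $Y\subset C$, in which a pair has weight
\[
\frac{|W(L_Y)|}{|(N_L(C)\cap N_L(Y))/S|}.
\]
The Cartan cosets containing $Y$ are the sets $YS$, with $S$ a maximal torus of $L_Y$. They are all conjugate under $L_Y$. It follows that the denominator is $|\pi_0(N_L(Y))|\,|W(L_Y)|$, and that each conjugacy class of relevant layers occurs once. Finally, Theorem \ref{compare} replaces $m_\cO(t)$ by $c_\cO(t)$.

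\begin{theorem}\label{main}
Let $H$ be a reductive spherical subgroup of $G$. For every $(\fg,K)$-module $M$ of finite length and every finite-dimensional representation $F$ of $H$, formula \eqref{intro main} holds. In it $Y$ runs over the $L$-conjugacy classes of relevant layers, $\cO$ runs over $\cR(\fg_Y)$, and $\kappa_\cO$ is given by \eqref{kappa}. \qed
\end{theorem}

\subsection{The sum of the constants}

Fix a relevant layer $Y$. Let $d_Y$ be the rank of $\C[\fq_Y]^{L_Y}$ as a module over the polynomial ring $\C[\fp_Y]^{\fk_Y}$. Let $b_Y$ be the number of components of a principal isotropy group of $L_Y$ on $\fq_Y$.

The constants only involve the pair $(\fg_Y,\fh_Y)$ and the group $L_Y$. So we replace $\mathbf G$ by the connected centralizer of a generic point of $Y$, replace $H$ by the connected group with Lie algebra $\fh_Y$, and drop the subscripts. Now $L$ is connected, and the central torus $Z$ is a relevant layer with the same constants.

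Let $L_x$ be a principal isotropy group on $\fq$. It contains $Z$. By Lemma \ref{ep},
\[
r\ \ge\ \dim\C[\fq]^L=\dim\fq-\dim\fl+\dim L_x=r-\dim Z+\dim L_x .
\]
For the last equality we used $\dim\fp=r+n(\fg)$ and $\dim\fh=n(\fg)+\dim Z$. Therefore
\begin{equation}\label{dims}
\dim\C[\fq]^L=r,\qquad |L_x/Z|=b_Y .
\end{equation}

We now specialize Proposition \ref{torus} to $\cM=\C[\cN]$. Here $m_\cO(t)=1$ for all $t\in Z$ and all $\cO$, and the Koszul factor cancels:
\begin{equation}\label{special}
\chi_\cM(k,s)\det(1-e^{-s}k\,|\,\fr)=\frac{\prod_{j=1}^r(1-e^{-d_js})}{\det(1-e^{-s}k\,|\,\fq)} .
\end{equation}
This function is positive. So the limit in Proposition \ref{torus} is a finite measure on the maximal torus. We divide it by $|W(L)|$ and regard it as a measure $\omega$ on the set of conjugacy classes of $L$. Let us compute $\omega(Z)$ in two ways.

Since the limit is a finite measure, its densities on the relevant layers of largest dimension are integrable. Their principal values are then ordinary integrals. Subtracting these and continuing downwards, we find that the same is true for every layer. A layer other than $Z$ either misses $Z$ or has larger dimension, so it gives no mass to $Z$. Thus $\omega(Z)=\sum\kappa_\cO$.

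On the other hand, let $F$ be a representation of $L$. The integral of \eqref{special} against $\chi_F(k^{-1})$ is $\prod(1-e^{-d_js})$ times the Hilbert series of $(\C[\fq]\otimes F^*)^L$. Its limit is the rank of this finitely generated module over $\C[\fp]^\fk$. The representation $\fq$ is real, so the generic fibre of $\fq_\C\to\operatorname{Spec}\C[\fq]^L$ is a single closed orbit $L_\C/(L_x)_\C$. The module therefore has rank $\dim F^{L_x}$ over $\C[\fq]^L$, and the limit is
\[
d_Y\dim F^{L_x}=d_Y\int_{L_x}\chi_F(k^{-1})\,dk .
\]
Hence $\omega$ is $d_Y$ times the image of the Haar measure of $L_x$. By \eqref{dims}, $\omega(Z)=d_Y/b_Y$.

\begin{theorem}\label{sum}
For every relevant layer $Y$,
\[
\sum_{\cO\in\cR(\fg_Y)}\kappa_\cO=\frac{d_Y}{b_Y}.
\]
\qed
\end{theorem}

\begin{remark}\label{triple}
The individual constants need not be equal, or even nonnegative. Let $H=SL(2,\R)$ be diagonal in $G=SL(2,\R)^3$, and let $Y=\{1\}$. The regular orbits correspond to triples of signs $\sigma_j$. Let $\pm ix$ be the weights of $X\in\fl$ on $\fr_\C$. Then \eqref{kappa} becomes
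\[
\kappa_\cO=\lim_{R\to\infty}\frac1{4\pi}\int_{-R}^R\frac{1+x^2}{\prod_{j=1}^3(1-i\sigma_jx)}\,dx .
\]
This is $-\frac14$ if the three signs agree, and $\frac14$ otherwise. The sum is $1$, in agreement with $d_Y=b_Y=2$.
\end{remark}

\section{The case of a symmetric subgroup}

Suppose that $H$ is open in the fixed group of an involution $\sigma$ of $\mathbf G$ defined over $\R$. Such a subgroup is spherical. We take $\theta$ commuting with $\sigma$, and $B$ invariant under $\sigma$.

Let $Y$ be relevant. The algebra $\fl_Y\oplus\fq_Y$ is the fixed algebra of $\sigma\theta$ in $\fg_Y$, written in its Cartan decomposition. Let $\fa$ be maximal abelian in $\fq_Y$. By \eqref{dims} and Chevalley's restriction theorem, $\fa$ is also maximal abelian in $\fp_Y$, and
\begin{equation}\label{db}
d_Y=\frac{|W(\fg_Y,\fa)|}{|N_{L_Y}(\fa)/Z_{L_Y}(\fa)|},\qquad b_Y=|Z_{L_Y}(\fa)/Z_Y| .
\end{equation}

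Let $c_M(t)$ be the mean of the numbers $c_\cO(t)$ over $\cO\in\cR(\fg_t)$. The second statement below is known (\cite{BP}, Section 4.5).

\begin{proposition}\label{equal}
The constants $\kappa_\cO$, $\cO\in\cR(\fg_Y)$, are all equal. For generic $t\in Y$ and $\fg_Y$-regular $X\in\fa$,
\[
\lim_{X\to0}D^G(t\exp X)^{1/2}\Theta_M(t\exp X)=|W(\fg_Y,\fa)|\,D^G(t)^{1/2}c_M(t).
\]
\end{proposition}

\begin{proof}
As in \cite{MPVZ2}, we relate different orbits by automorphisms. Each of $\sigma$, $\theta$ and complex conjugation acts on $\exp(i\ad\fa)$ by inversion. So the elements of $A_2$ are real automorphisms of $\fg_Y$ commuting with $\sigma$ and $\theta$. They act by isometries on $\fl_Y/\fz_Y$ and on $\fr_Y$, and they permute $\cR(\fg_Y)$ transitively. A change of variables in \eqref{kappa} gives the first statement.

The group $A_2$ also fixes $\fa$ pointwise, so all the $\hat\mu_\cO$ agree on $\fa$. The second statement now follows from \eqref{sum mu} and \eqref{germ}.
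\end{proof}

Together with Theorems \ref{main} and \ref{sum}, this gives

\begin{theorem}\label{symmetric}
Let $H$ be a symmetric subgroup of $G$. With $d_Y$ and $b_Y$ as in \eqref{db},
\[
\EP(M,F)=\sum_Y\frac{d_Y}{b_Y\,|\pi_0(N_L(Y))|}\,\pv\!\int_YD^H(t)\,c_M(t)\,\chi_F(t^{-1})\,dt,
\]
the sum being over the $L$-conjugacy classes of relevant layers. \qed
\end{theorem}

For the diagonal subgroup of $H\times H$, a layer is relevant only if $\fh_Y$ is a compact Cartan subalgebra of $\fh$. The theorem then reduces to the equality of $\EP$ with the elliptic pairing, proved in \cite{HMS}.

\section{The case $H=K$}

Let $\sigma=\theta$, so that $H$ is open in $K$. There is no higher homology. Also $\fq_Y=\fp_Y$, so $d_Y=1$, and $b_Y$ is the number of components of the intersection of $L_Y$ with a real Borel subgroup of the centralizer. For $H=K^0$, Theorem \ref{symmetric} is the formula for $K$-types conjectured in \cite{W}, Section 7, with our regularization. We finish by rewriting the case $H=K$ in terms of Cartan subgroups.

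\begin{proposition}\label{cartans}
The pairs $(Y,\fa)$, with $Y$ relevant and $\fa$ maximal abelian in $\fp_Y$, correspond bijectively to the pairs $(J,Y)$, with $J=TA$ a $\theta$-stable Cartan subgroup and $Y$ a component of $T=J\cap K$. For generic $t\in Y$,
\[
\frac{D^K(t)}{D^G(t)^{1/2}}=\frac{\prod_{\alpha\in\Delta_c^+}|1-\alpha(t)|}{\prod_{\beta\in\Delta_n^+}|1-\beta(t)|}.
\]
\end{proposition}

\begin{proof}
Given $(Y,\fa)$, we see from \eqref{dims} that the centralizer of $\fa$ in $\fg_Y$ is $\fz_Y\oplus\fa$. This is a Cartan subalgebra of $\fg_Y$, and hence of $\fg$. If $J$ is its centralizer in $G$, then $Y$ is a component of $J\cap K$.

Conversely, let $t$ be generic in a component of $T$. Roots that are not real are nonconstant on this component, so all roots of $\fg_t$ are real. Thus $[\fg_t,\fg_t]$ is split, $\fa$ is maximal abelian in $\fp_t$, $\fz_t=\ft$, and $\dim\fk_t=\dim\ft+n(\fg_t)$. So the component is a relevant layer.

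Finally, the square of $D^K(t)/D^G(t)^{1/2}$ is $\det(1-t\,|\,\fk/\fk_t)/\det(1-t\,|\,\fp/\fp_t)$. A generic element of $\fa$ gives a $T$-equivariant isomorphism between the orthogonal complements of the centralizers of $\fa$ in $\fk$ and in $\fp$. Their contributions cancel, and only the imaginary roots remain.
\end{proof}

Use Proposition \ref{equal} to replace $c_M(t)$ by $\Theta^J_M(t)$ in Theorem \ref{symmetric}. The group $L_Y$ is transitive on the maximal abelian subspaces of $\fp_Y$, so the integral over $Y$ acquires the denominator
\[
|\pi_0(N_K(Y))|\;b_Y\;|W(\fg_Y,\fa)|=|(N_K(Y)\cap N_K(J))/T^0| .
\]
If we sum over all components of $T$ instead of their conjugacy classes, the denominator becomes $|N_K(J)/T^0|=|W(G,J)|\,|\pi_0(T)|$. The last factor is absorbed by giving $T$ total mass one.

\begin{theorem}\label{ktypes}
Let $G$ be the group of real points of a connected reductive group. For every $(\fg,K)$-module $M$ of finite length and every irreducible representation $F$ of $K$, the multiplicity $[M:F]$ is given by \eqref{intro K}. \qed
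\end{theorem}

As an example, let $M$ be the discrete series module of $SL(2,\R)$ with lowest weight $k+1$, and let $F$ have weight $l\equiv k+1\pmod 2$. The compact Cartan subgroup contributes
\[
\pv\frac1{2\pi}\int_0^{2\pi}\frac{e^{i(k+1-l)\phi}}{1-e^{2i\phi}}\,d\phi=\frac12\sgn(l-k).
\]
For the split Cartan subgroup, $\Theta^J_M(\pm1)=(\pm1)^{k+1}$ and $|W(G,J)|=2$, so it contributes $\frac12$. The total is $1$ for $l>k$ and $0$ for $l<k$.

The following table lists the constants at the layer $Y=\{1\}$ for several pairs with connected $H$. The last row is Remark \ref{triple}, and the others follow from \eqref{db}, Theorem \ref{sum} and Proposition \ref{equal}. In the table $n=p+q$.

\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{cccccc}
\hline\hline
$G$&$H$&$d_Y$&$b_Y$&$\#\cR(\fg)$&$\kappa_\cO$\\
\hline
$SL(n,\R)$&$SO(n)$&$1$&$2^{n-1}$&$\gcd(n,2)$&$2^{1-n}/\gcd(n,2)$\\
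$SL(n,\R)$&$SO_e(p,q)$, $pq\ne0$&$\binom np$&$2^{n-2}$&$\gcd(n,2)$&$2^{2-n}\binom np/\gcd(n,2)$\\
$SL(n,\C)$&$SO(n,\C)$&$1$&$2^{n-1}$&$1$&$2^{1-n}$\\
$Sp(2n,\R)$&$U(p,q)$&$\binom np$&$2^n$&$2$&$2^{-n-1}\binom np$\\
$Sp(2n,\R)$&$GL(n,\R)^0$&$2^n$&$2^{n-1}$&$2$&$1$\\
$SL(2,\R)^3$&$SL(2,\R)$&$2$&$2$&$8$&$\pm\frac14$\\
\hline\hline
\end{tabular}
\end{center}

\end{document}
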